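\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\conv}{conv}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Polyhedral surfaces of type $\{5,5\}$ and of unbounded fatness]
{Polyhedral Surfaces of Type $\{5,5\}$\\ and of Unbounded Fatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
  We construct closed surfaces in $\R^3$ that consist of convex pentagons, five at every vertex. They exist for every
  sufficiently large genus. This answers the question, open since the work of McMullen, Schulz, and Wills (1982, 1983),
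  whether an equivelar surface of type $\{p,q\}$ with $p,q\ge5$ can be realized in~$\R^3$. The surfaces arise by
  ``resolving'' the vertices of two triangulated tori with a common vertex set. The same method yields the exact number
  of their moduli.

  A second construction produces closed surfaces in $\R^3$ with convex faces for which the average size of a face and
  the average degree of a vertex are both arbitrarily large. So the ``fatness'' $f_1/(f_0+f_2)$ of polyhedral surfaces
  is unbounded. As a consequence we determine all linear inequalities that hold asymptotically for their $f$-vectors.
\end{abstract}
\maketitle

\section{Introduction}

A closed polyhedral surface is \emph{equivelar} of type $\{p,q\}$ if its faces are convex $p$-gons and its vertices have
degree~$q$. McMullen, Schulz, and Wills \cite{MSW82,MSW83} began the study of such surfaces in~$\R^3$. They realized the
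types $\{3,q\}$, $\{4,q\}$, and $\{p,4\}$ for arbitrarily large $p$ and~$q$, and in this way found their surfaces ``of
unusually large genus''. In each of these families one of the two parameters is at most~$4$. Whether any type with
$p,q\ge5$ occurs in~$\R^3$ has remained open; see Sulanke and Lutz~\cite{SL}, and Brehm and Schulte~\cite{BS} for a
survey of the area.

The difficulty lies in having a surface that is both finite and embedded in three dimensions. Coxeter's skew
polyhedron of type $\{6,6\}$ is embedded in~$\R^3$, but it is infinite~\cite{Cox}. R\"orig and Ziegler~\cite{RZ} found
closed surfaces of all types $\{p,2q\}$ in wedge products, and thus in~$\R^5$. Their projection to $\R^3$ works for type
$\{p,4\}$, while R\"orig and Sanyal~\cite{RS} showed that it cannot work if $p>3$ and $q>2$. For odd degrees there is also
a counting obstruction, due to Betke and Gritzmann~\cite{BG}.

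In the first part of this paper we settle the existence question: \emph{For every sufficiently large $g$ there is an
equivelar surface of type $\{5,5\}$ and genus~$g$ in~$\R^3$} (Theorem~\ref{thm:55}). We start from two nested
triangulated tori that touch in all their vertices. The plane of a triangle can be shifted independently at its three
corners. We use this freedom to open every point of contact into a small skew quadrilateral, in such a way that each
triangle loses two of its corners. The proof also shows that the realization space is a manifold of dimension $4(g-1)$
near these surfaces.

In the second part we ask whether large faces and large degrees exclude each other on average. In analogy with the
parameter that Eppstein, Kuperberg, and Ziegler~\cite{EKZ} introduced for $4$-polytopes, we call $f_1/(f_0+f_2)$ the
\emph{fatness} of a surface with $f_0$ vertices, $f_1$ edges, and $f_2$ faces. It is smaller than~$2$ for the three
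families above. There is a natural reason to expect a bound: A realization has to satisfy $2f_1$ incidence conditions
with only $3(f_0+f_2)$ parameters for the vertices and the planes. Nevertheless, \emph{the fatness of polyhedral surfaces
in~$\R^3$ is unbounded} (Theorem~\ref{thm:fat}). For all $p\ge3$ and $q\ge2$ we obtain fatness at least $pq/(p+10q)$,
where type $\{p,2q\}$ would give $pq/(p+2q)$. This answers the asymptotic linear version of Ziegler's ``geometric
construction problem''~\cite{Z}, which asks for the $f$-vectors of polyhedral surfaces (Corollary~\ref{cor:fvectors}).

The fat surfaces are not equivelar. The existence of the types $\{p,q\}\ne\{5,5\}$ with $p,q\ge5$ remains open, as far
as it is not excluded by~\cite{BG}.

\section{From pinched surfaces to polyhedral surfaces}
\label{sec:resolutions}

This section provides the tool for the first construction. It reduces the realization of a surface to a triangulated
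complex together with one linear problem at each of its vertices.

\subsection{Complexes and perturbations}

A \emph{polyhedral surface} is a finite set of convex polygons in $\R^3$, its \emph{faces}, such that any two of them are
disjoint or meet in a common vertex or a common edge, and such that their union is a connected $2$-manifold. It is
closed unless we say otherwise. We use the strict version of this notion: All angles of the faces are smaller
than~$\pi$, and faces with a common edge are not coplanar. The \emph{corner cone} of a face $F$ at a vertex $v$ is
$C(F,v):=\cone(F-v)$.

A \emph{fan} is a finite set of pointed polyhedral cones any two of which meet in a common face. We shall use the
following standard fact several times.

\begin{lemma}[Stability]\label{lem:stable}
  Consider a fan of cones of dimension at most $3$ in $\R^d$, with a generator chosen on each ray. If the generators are
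  perturbed by a sufficiently small amount, and no cone gains dimension, then the result is a fan of the same
  combinatorial type.
\end{lemma}

\begin{proof}
  Each single cone keeps its type, since the vertices of a convex polygon stay in convex position. After subdividing the
  $3$-dimensional cones by diagonals we may assume that all cones are simplicial. Two simplicial cones with generator
  sets $A$ and $B$ meet in $\cone(A\cap B)$ if and only if some linear form is zero on $A\cap B$, positive on
  $A\setminus B$, and negative on $B\setminus A$. As $A\cap B$ is linearly independent, this is an open condition.
\end{proof}

The lemma also applies to complexes of bounded or unbounded polygons in $\R^3$. For this we represent a vertex $\xi$ by
$(\xi,1)\in\R^4$ and the direction $d$ of an unbounded edge by $(d,0)$.

\subsection{Resolutions}

A \emph{pinched surface} is a connected geometric simplicial complex $K$ in $\R^3$, formed by triangles, in which every
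edge lies in exactly two triangles, and these are not coplanar. The link of a vertex may consist of several cycles.

\begin{definition}[resolution]\label{def:resolution}
  A \emph{resolution} of $K$ at a vertex $v$ is a polyhedral complex $R_v$ of unbounded convex polygons $R(T,v)$, one for
  each triangle $T\ni v$, such that
  \begin{enumerate}
  \item[(R1)] $R_v$ is a connected $2$-manifold without boundary, in which adjacent polygons are not coplanar,
  \item[(R2)] the recession cone of $R(T,v)$ is $C(T,v)$, and
  \item[(R3)] if $T$ and $T'$ share an edge $vv'$, then $R(T,v)$ and $R(T',v)$ share their unbounded edge of direction
    $v'-v$.
  \end{enumerate}
  Let $n_T$ be a normal vector of $T$. By (R2) there are numbers $h_{T,v}$ with
  \begin{equation}\label{eq:local}
    \langle n_T,\xi\rangle=h_{T,v}\qquad\text{for all $T\ni v$ and all vertices $\xi$ of $R(T,v)$.}
  \end{equation}
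  The resolution is \emph{nondegenerate} if these linear equations, in which both the points $\xi$ and the numbers
  $h_{T,v}$ are regarded as unknowns, are linearly independent.
\end{definition}

The corner cones at $v$ form a fan. So by (R2) and (R3) the cones in $\R^4$ that represent $R_v$ form a fan as well.

\begin{lemma}[Resolutions persist]\label{lem:persist}
  If a fan of corner cones has a nondegenerate resolution, then so has its image under a linear isomorphism, and so has
  every sufficiently small perturbation of it. The combinatorial type of the resolution stays the same.
\end{lemma}

\begin{proof}
  The first claim is clear. The system \eqref{eq:local} has full row rank. Hence after a small change of the
  normals~$n_T$ it still has full row rank, and it has a solution near the given one. Now apply Lemma~\ref{lem:stable}.
\end{proof}

\begin{theorem}[Resolving all vertices]\label{thm:resolve}
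  Let $K$ be a finite pinched surface with a nondegenerate resolution $R_v$ at each vertex $v$. Then there is a
  polyhedral surface $S\subset\R^3$ with one face $F_T$ for each triangle $T$ of $K$. Its vertices correspond to the
  vertices of the complexes $R_v$ and have the same degrees. The vertices of $F_T$ correspond to those of the three
  polygons $R(T,v)$, $v\in T$.

  Moreover, the equations for the incidences between the vertices and the planes of the faces have linearly independent
  differentials at~$S$.
\end{theorem}

\begin{proof}
  We first solve the incidence equations. Let $\ell_T$ be the affine function with gradient $n_T$ that vanishes on~$T$.
  For each vertex $v$ of $T$ choose an affine function $\lambda_{T,v}$ on $\R^3$ that is $1$ at $v$ and $0$ at the other
  two vertices of $T$. For $\eps>0$ let $E_T$ be the plane
  \[
  \ell_T\ =\ \eps\sum_{v\in T}h_{T,v}\,\lambda_{T,v}.
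  \]
  The point $v+\eps\xi$ lies on $E_T$ if and only if
  \begin{equation}\label{eq:global}
    \Big\langle n_T-\eps\sum_{v'\in T}h_{T,v'}\nabla\lambda_{T,v'}\,,\ \xi\Big\rangle\ =\ h_{T,v}.
  \end{equation}
  We impose \eqref{eq:global} for all pairs $v\in T$ and all vertices $\xi$ of $R(T,v)$. For $\eps=0$ this system splits
  into the systems \eqref{eq:local}, which have disjoint sets of unknowns. So it has full row rank. By the implicit
  function theorem, \eqref{eq:global} has solutions for small $\eps>0$ that converge to the data of the given
  resolutions as $\eps\to0$, and its Jacobian has full row rank at these solutions. For fixed $\eps>0$ the unknowns
  $\xi$ and $h$ are local coordinates for the vertices $v+\eps\xi$ and the planes $E_T$. This will give the last claim of
  the theorem.

  Next we describe the faces. Let $vv'$ be the common edge of $T$ and $T'$. Let $\xi$ and $\xi'$ be the vertices at which
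  the corresponding unbounded edges of $R_v$ and $R_{v'}$ begin. We join $v+\eps\xi$ to $v'+\eps\xi'$ by a \emph{long
  edge}. It lies in $E_T\cap E_{T'}$, and it converges to~$vv'$. Thus each plane $E_T$ contains a closed polygon made of
  three long edges and of three short chains, where a chain may be a single point. The directions of its edges converge
  to those of the edges of the three polygons $R(T,v)$. The boundary of $R(T,v)$ is convex, and its total turning is the
  exterior angle of $T$ at~$v$. So for small $\eps$ the closed polygon turns strictly to the same side at each vertex,
  with total turning~$2\pi$. Hence it bounds a convex polygon~$F_T$.

  Finally we check the intersections. Since $F_T$ converges to $T$, disjoint triangles yield disjoint faces. For
  $T\ni v$ let $R^\eps(T,v)\supset F_T$ be the unbounded polygon that is bounded by the short chain at $v$ and by the rays
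  that prolong the two adjacent long edges. In the coordinates $(x-v)/\eps$ these polygons are a small perturbation
  of~$R_v$. By Lemma~\ref{lem:stable} they intersect as the polygons of $R_v$ do. So two faces whose triangles contain $v$
  are disjoint, or they meet in the prescribed vertex, short edge, or long edge. The vertex links are those of the
  resolutions, and adjacent faces are not coplanar. The surface is connected because $K$ and all the $R_v$ are.
\end{proof}

\section{The equivelar surfaces of type $\{5,5\}$}
\label{sec:55}

We now describe an infinite periodic pinched surface and an explicit resolution for its vertices. Then we wrap the
complex around a torus to make it finite.

\subsection{Two triangulations on a parabolic cylinder}

Let $Q(x,y):=(x+2y)^2$. For $c\in\Z^2$ we write $\hat c:=(c,Q(c))\in\R^3$. Consider the two translation invariant
triangulations $\mathcal A$ and $\mathcal B$ of the plane with vertex set $\Z^2$ in which the neighbors of the origin
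are $a_1,\dots,a_6$ and $b_1,\dots,b_6$, respectively. These are given in counterclockwise order by the following table,
together with $a_{i+3}=-a_i$ and $b_{i+3}=-b_i$.
\[
\begin{array}{c|ccc|ccc}
 i & a_i & Q(a_i) & \alpha_i & b_i & Q(b_i) & \beta_i\\ \hline
 1 & (1,0)  & 1 & x+4y  & (2,1) & 16 & -17x+50y\\
 2 & (0,1)  & 4 & 3x+4y & (3,2) & 49 & 31x-22y\\
 3 & (-1,1) & 1 & -x    & (1,1) & 9  & -25x+34y
\end{array}
\]
Here $\alpha_i$ is the linear form that agrees with $Q$ at $a_i$ and $a_{i+1}$, and $\beta_i$ agrees with $Q$ at $b_i$
and $b_{i+1}$. Indices are read modulo $6$, and we have $\alpha_{i+3}=-\alpha_i$ and $\beta_{i+3}=-\beta_i$.

Let $K_\infty$ be the set of all triangles of $\mathcal A$ and of $\mathcal B$, with each vertex $c$ lifted to $\hat c$.
The lattice translations lift to affine maps of $\R^3$ that preserve $K_\infty$, so all its vertices are affinely
equivalent. The twelve corner cones at the origin are
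\[
C_i:=\cone(\hat a_i,\hat a_{i+1})\qquad\text{and}\qquad D_i:=\cone(\hat b_i,\hat b_{i+1}).
\]
They lie in the planes $z=\alpha_i$ and $z=\beta_i$, respectively.

\begin{lemma}\label{lem:model}
  The lifts of $\mathcal A$ and $\mathcal B$ meet only in their vertices. Thus $K_\infty$ is a pinched surface.
\end{lemma}

\begin{proof}
  We pass from $\mathcal A$ to $\mathcal B$ by flips, as in the layered triangulations of Floyd and Hatcher~\cite{FH}. A
  lattice basis $c,d$ defines a tiling by parallelograms. Replace the diagonal $c-d$ by $c+d$ in all of them. This
  changes the height of the lift at their centers by $\frac14(Q(c+d)-Q(c-d))$. If this number is positive, then the lift
  is raised strictly over the interior of each parallelogram, and it is unchanged elsewhere.

  We do this for the bases $\{(1,0),(0,1)\}$, $\{(1,0),(1,1)\}$, and $\{(1,1),(2,1)\}$ in turn. It replaces $a_3$ by
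  $b_3$, then $a_2$ by $b_1$, and then $a_1$ by $b_2$. Each time the value of $Q$ increases. A point outside $\Z^2$ that
  is not raised in the first two steps lies inside an edge of direction $a_1$, so it is raised in the third step.
  The table shows that adjacent triangles are not coplanar.
\end{proof}

\subsection{The resolution of a vertex}

Let $\rho(x,y,z):=(-x,-y,z)$, and put
\[
\xi_0:=(1122,\,739,\,0),\quad \xi_1:=(731,\,569,\,-1853),\quad \xi_2:=\rho\xi_0,\quad \xi_3:=\rho\xi_1 .
\]
These four points are affinely independent. We call the skew quadrilateral $\xi_0\xi_1\xi_2\xi_3$ the \emph{rim}. Define
\begin{align*}
  A_1&:=\xi_0+C_1, & A_2&:=[\xi_0,\xi_1]+C_2, & A_3&:=[\xi_1,\xi_2]+C_3, & A_{i+3}&:=\rho A_i,\\
  B_1&:=[\xi_0,\xi_1]+D_1, & B_2&:=\xi_1+D_2, & B_3&:=[\xi_1,\xi_2]+D_3, & B_{i+3}&:=\rho B_i .
\end{align*}

\begin{proposition}\label{prop:rim}
  The twelve sets $A_i,B_i$ form a nondegenerate resolution of $K_\infty$ at the origin. It has four vertices, each of
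  degree~$5$.
\end{proposition}

\begin{proof}
  The vector $\xi_1-\xi_0=-17\,(23,10,109)$ satisfies $z=\alpha_2=\beta_1$. The vector $\xi_2-\xi_1=-109\,(17,12,-17)$
  satisfies $z=\alpha_3=\beta_3$. So all twelve sets are planar, and (R2) holds.

  Now we project to the $(x,y)$-plane. Let
  \[
  \nu_1:=-10x+23y\qquad\text{and}\qquad \nu_2:=-12x+17y .
  \]
  The rim projects to the boundary of the parallelogram $\Pi=\{|\nu_1|\le5777,\ |\nu_2|\le901\}$, in counterclockwise
  order. The edge $\xi_0\xi_1$ goes to the side $\nu_1=5777$, and $\xi_1\xi_2$ goes to the side $\nu_2=901$. The values
  of $\nu_1$ at $a_2,a_3,b_1,b_2$ are $23,33,3,16$. The values of $\nu_2$ at $a_3,a_4,b_3,b_4$ are $29,12,5,7$. All of
  these are positive. Hence each segment in the definition of a polygon is an edge of that polygon, and the projected
  polygon lies on the outer side of the corresponding side of~$\Pi$. The unbounded edges are
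  \[
  \hat a_1,\hat a_2,\hat b_1\ \text{ at }\xi_0,\qquad\qquad \hat a_3,\hat b_2,\hat b_3\ \text{ at }\xi_1,
  \]
  together with their images under $\rho$. Each of them is shared as required in (R3), and the two projected polygons lie
  on its two sides.

  Consider $\Pi$ together with the projections of $A_1,\dots,A_6$. The number of these polygons that cover a generic
  point does not change when the point crosses an edge. It is $1$ far out in a generic direction. So the projections of
  the $A_i$ tile the closure $\Omega$ of the complement of $\Pi$, and $\bigcup A_i$ is the graph of a continuous piecewise
  linear function $\varphi_A$ on~$\Omega$. In the same way $\bigcup B_i$ is the graph of a function $\varphi_B$
  on~$\Omega$. The two functions agree on $\partial\Pi$.

  We claim that $\varphi_B>\varphi_A$ on $\Omega\setminus\partial\Pi$. Each point of the projection of $B_j$ can be
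  reached from $\partial\Pi$, within this projection, by moving first in direction $b_j$ and then in
  direction~$b_{j+1}$. In the directions $\pm b_1,\pm b_2,\pm b_3$ the function $\varphi_B$ grows along such a path at
  the rates $16,49,9$. The rates for $\varphi_A$ are at most $\max_i|\alpha_i(b_j)|$, that is, at most $10,17,7$. This
  proves the claim.

  So the two graphs meet exactly in the rim, and the twelve polygons form a polyhedral complex. Around $\xi_0$ we find
  the cycle $A_6,A_1,A_2,B_1,B_6$, and around $\xi_1$ the cycle $A_2,A_3,B_3,B_2,B_1$. The forms $\alpha_i,\beta_i$ are
  pairwise distinct. This gives (R1) and the degrees.

  The system \eqref{eq:local} has $20$ equations in $24$ unknowns. In a solution the numbers $h$ are determined by the
  four points. Each of the four edges between these points is parallel to two non-parallel planes, so it is a multiple of
  the corresponding edge vector of the rim. These four vectors span $\R^3$, so up to a factor they satisfy only one
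  linear relation. Thus each solution arises from the rim by scaling and translation. The solution space has
  dimension~$4$, and the rank is~$20$.
\end{proof}

\subsection{Wrapping around a torus}

It is convenient to use the lattice coordinates $(u,y)$ with $u=x+2y$. Then the vertices of $K_\infty$ are the points
$(u,y,u^2)$. For a large integer $N$ let $m:=\lfloor N^{1/3}\rfloor$, and write $N=\kappa m+r$ with $0\le r<m$. Put
\begin{equation}\label{eq:angles}
  \theta:=\frac{2\pi}N(\kappa u+ry),\quad \psi:=\frac{2\pi}N(my-u),\qquad\text{so that}\qquad
  u=\frac{m\theta-r\psi}{2\pi},\quad y=\frac{\theta+\kappa\psi}{2\pi}.
\end{equation}
We send the lattice point $(u,y)$ to the point
\[
\big((2+\cos\theta)\cos\psi,\ (2+\cos\theta)\sin\psi,\ \sin\theta\big)
\]
on a torus of revolution. Two lattice points have the same image if and only if their difference lies in the lattice
spanned by $(m,1)$ and $(-r,\kappa)$. This lattice has index $N$, and the length of its shortest nonzero vector tends to
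infinity with~$N$. Let $K_N$ be the set of the $4N$ flat triangles that are spanned by the images of the vertex triples
of $\mathcal A$ and~$\mathcal B$.

\begin{lemma}\label{lem:torus}
  For large $N$ the triangles of $K_N$ form a pinched surface with $N$ vertices. Up to linear isomorphisms, its fans of
  corner cones converge uniformly to that of $K_\infty$ as $N\to\infty$.
\end{lemma}

\begin{proof}
  Fix a vertex, with angles $\theta_0,\psi_0$. A lattice step $(u,y)$ of bounded length changes the angles by
  \[
  \theta=2\pi u/m+O(m^{-2})\qquad\text{and}\qquad\psi=2\pi y/m^2+O(m^{-3}).
  \]
  We use the orthonormal frame at the vertex that is given by the meridian, the parallel, and the inner normal of the
  torus. In this frame the step leads to the point
  \[
  \big(\sin\theta+O(\psi^2),\ \ (2+\cos(\theta_0+\theta))\sin\psi,\ \ 1-\cos\theta+O(\psi^2)\big).
  \]
  Divide the three coordinates by $2\pi/m$, by $2\pi(2+\cos\theta_0)/m^2$, and by $2\pi^2/m^2$. The result is
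  $(u,y,u^2)+O(1/m)$, uniformly in the chosen vertex. So every piece of $K_N$ of bounded size in the lattice is affinely
  equivalent to a small perturbation of a piece of~$K_\infty$. By Lemmas~\ref{lem:stable} and~\ref{lem:model} it is
  embedded.

  Extend $\theta$ and $\psi$ to a neighborhood of the torus by the nearest point projection. On a triangle of $K_N$ the
  angle $\theta$ varies by $O(1/m)$, since the triangle has diameter $O(1/m)$. The angle $\psi$ varies by $O(1/m^2)$,
  since it takes its extreme values at the vertices. By \eqref{eq:angles}, two triangles that meet therefore lie in a
  common piece whose size is bounded independently of~$N$. So they meet in a common face.
\end{proof}

\begin{theorem}[Surfaces of type $\{5,5\}$]\label{thm:55}
  For every sufficiently large $g$ there is a polyhedral surface of genus $g$ in $\R^3$ all of whose faces are convex
  pentagons and all of whose vertices have degree~$5$.
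\end{theorem}

\begin{proof}
  Let $N=g-1$. By Lemmas~\ref{lem:persist} and~\ref{lem:torus}, each vertex of $K_N$ has a nondegenerate resolution of
  the combinatorial type described in Proposition~\ref{prop:rim}. Theorem~\ref{thm:resolve} yields a polyhedral surface
  with $4N$ faces and with $4N$ vertices of degree~$5$.

  The three corners of a triangle of $\mathcal A$ or $\mathcal B$ have the indices $1,3,5$ or $2,4,6$. So each residue
  class modulo $3$ occurs once. The polygons $A_1,A_2,A_3$ have $1,2,2$ vertices, and $B_1,B_2,B_3$ have $2,1,2$ vertices.
  Hence all faces are pentagons, and the $f$-vector is $(4N,10N,4N)$. A closed surface in $\R^3$ is orientable, so the
  Euler characteristic $-2N$ gives the genus $N+1$.
\end{proof}

For the surfaces of type $\{p,4\}$ in~\cite{RZ}, the lower bound proved there for the number of moduli is logarithmic in
the genus. For our surfaces we get the exact number, and it is linear.

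\begin{corollary}[Moduli]\label{cor:moduli}
  Near each of the surfaces of Theorem~\ref{thm:55}, the realization space is a smooth manifold of dimension $4(g-1)$.
  This includes the $15$ dimensions that come from projective transformations.
\end{corollary}

\begin{proof}
  By Theorem~\ref{thm:resolve} the incidence equations locally define a manifold of dimension $3f_0+3f_2-2f_1=4N$. By
  Lemma~\ref{lem:stable} all nearby solutions are realizations.
\end{proof}

\begin{remark}
  Independent incidence equations require $3f_0+3f_2>2f_1$. For type $\{p,q\}$ this means $\frac1p+\frac1q>\frac13$. So
  the only further types with $p,q\ge5$ that Theorem~\ref{thm:resolve} could produce are $\{5,6\}$, $\{6,5\}$, $\{5,7\}$,
  and $\{7,5\}$.
\end{remark}

\section{Realizing fat surfaces}
\label{sec:fat}

In a fat surface most incidences must be consequences of the others, so we need a different method. We first construct
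a surface with boundary, by an induction that gives one more vertex to every face in each step. Then we close it up with
the help of a parallel copy. Throughout this section an integer $q\ge2$ is fixed.

\subsection{Folded surfaces}

We call the plane $z=0$ the \emph{floor}. None of the faces that follow is parallel to the $y$-axis. So each face $F$
determines a linear form
\[
\ell_F\ =\ y-m_Fx-m'_Fz
\]
that is constant on $F$. We call $m_F$ the \emph{slope} of $F$. An interior edge is a \emph{fold} with \emph{upper face}
$F$ and \emph{lower face} $G$ if, for a point $o$ of the edge, $\ell_G\ge0$ on $F-o$ and $\ell_F\le0$ on $G-o$.

\begin{definition}[folded surface]\label{def:folded}
  A \emph{folded surface of length} $L\ge0$ is a polyhedral surface $S$ with boundary that has the following
  properties.
  \begin{enumerate}
  \item[(F1)] Each face has $L+3$ vertices $u,v_0,\dots,v_L,w$, in cyclic order. Its boundary edges are $wu$ and $uv_0$.
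    The vertex $u$ lies in one face, $v_0$ and $w$ lie in two faces, and $v_1,\dots,v_L$ are interior vertices of
    degree~$2q$. We call $w$ the \emph{tip} of the face.
  \item[(F2)] $S$ lies in the halfspace $z\ge0$, and it meets the floor exactly in its tips. Each face has just one point
    on the floor.
  \item[(F3)] Every interior edge is a fold. At each tip the upper face has larger slope than the lower face.
  \item[(F4)] There are numbers $s_F\neq0$ for the faces and vectors $X_v\in\R^3$ for the vertices such that
    $\ell_F(X_v)=s_F$ whenever $v\in F$. For adjacent faces the numbers $s_F$ have opposite signs.
  \end{enumerate}
\end{definition}

Property (F4) describes a ``parallel redrawing'' of the planes, in the sense of Whiteley~\cite{W}. It will provide the
parallel copy. If $v$ lies in just two faces, then we may add to $X_v$ any vector parallel to their common edge.

The two triangles with $w=(0,0,0)$, $v_0=(0,0,1)$, and $u=(1,\pm1,1)$ form a folded surface of length~$0$, with
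$X_v=(1,0,0)$ for all~$v$.

\subsection{Adding a vertex to every face}

For the induction step we take affine copies of $S$ that are indexed by one number in $\{0,\dots,q-1\}$ for each tip. The
position of a tip will not depend on its own index. This is modeled on the wedge product~\cite{RZ}, where copies of a
polygon carry one index for each edge.

\begin{proposition}\label{prop:folded}
  There are folded surfaces of every length $L\ge0$.
\end{proposition}

\begin{proof}
  Let $S$ be a folded surface of length $L$, and let $W$ be its set of tips. We construct one of length $L+1$ in five
  steps. The construction has three parameters, which are chosen in this order: a small $\eta>0$, a large $H$, and a
  small $\eps>0$.

  \emph{Step 1: The copies.} A small shear $x\mapsto x+\tau y$ preserves (F1)--(F4), so we may assume that the tips have
  distinct $x$-coordinates~$x_w$. We may also assume that $X_w$ is parallel to the floor for each tip~$w$. Let
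  $\delta_w>0$ be the difference of the two slopes at~$w$. Let $\Sigma:=\{0,\dots,q-1\}^W$. Choose generic numbers
  $M_w>\delta_w$ and $\gamma_w>0$, so that
  \begin{itemize}
  \item the sum $\gamma(\sigma):=\sum_w\sigma_w\gamma_w$ determines $\sigma\in\Sigma$, and
  \item for each $w$ the sum $\sum_{w'}\sigma_{w'}M_{w'}(x_w-x_{w'})$ determines all $\sigma_{w'}$ with $w'\neq w$.
  \end{itemize}

  Now we stretch $S$ by the factor $H$ in the $z$-direction, and again call the result $S$. This does not change the
  tips, the slopes, the numbers $s_F$, or the vectors $X_w$ at the tips. By (F2) each face with tip $w$ now lies in
  $w+C_H$, where $C_H=\{|x|,|y|\le cz/H\}$ and $c$ does not depend on~$H$. For $\sigma\in\Sigma$ we define an affine
  isomorphism
  \[
  g_\sigma(x,y,z)\ :=\ (x,y,z)+\sum_{w\in W}\sigma_w\,\big(\eta\gamma_wz,\ M_w(x-x_w)+\gamma_wz,\ 0\big).
  \]
  Its linear part $\bar g_\sigma$ fixes $(0,1,0)$. Hence $\ell_{g_\sigma F}=\ell_F\circ\bar g_\sigma^{-1}$, and folds are
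  mapped to folds. The slope of $g_\sigma F$ is $m_F+\sum_w\sigma_wM_w$.

  \emph{Step 2: The copies meet only in tips.} By our choices, $g_\sigma(w)=g_{\sigma'}(w')$ holds if and only if $w=w'$
  and $\sigma,\sigma'$ agree outside~$w$. We call the points $g_\sigma(w)$ \emph{junctions}.

  As $H\to\infty$, the cone $g_\sigma(w+C_H)$ shrinks to the ray from $g_\sigma(w)$ with direction
  $(\eta\gamma(\sigma),\gamma(\sigma),1)$. Consider two such rays, for $(\sigma,w)$ and $(\sigma',w')$ with
  $\sigma\ne\sigma'$. They are not parallel. If $w=w'$, then their $x$-coordinates differ at every height $z>0$. If
  $w\ne w'$, then their $y$-coordinates agree at no more than one height, which does not depend on~$\eta$. At this height
  the $x$-coordinates differ by $x_w-x_{w'}+O(\eta)$, which is not zero for small~$\eta$. So the rays can meet only in a
  common starting point. For large $H$ the same is true for the cones. Thus the copies $g_\sigma(S)$ are disjoint, except
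  that exactly $q$ of them share a tip at each junction.

  \emph{Step 3: A fan at each junction.} Fix a junction $o=g_\sigma(w)$. Let $F$ and $G$ be the upper and the lower face
  at $w$. Let $F_j$ and $G_j$ be their copies at $o$, where $j=\sigma_w$. We write $M,\gamma,\delta$ for
  $M_w,\gamma_w,\delta_w$. Let $e_j$ be the direction of the common edge of $F_j$ and $G_j$, scaled to have $z=1$. Let
  $d_j$ be the vector with $z=-1$ that is parallel to both $F_j$ and $G_{j+1}$, where indices are read modulo~$q$. It
  exists because the two slopes differ. We claim:
  \begin{enumerate}
  \item[(a)] The $2q$ cones $\cone(e_j,d_j)$ and $\cone(d_{j-1},e_j)$ form a fan, in which they are arranged in a single
    cycle of length $2q$.
  \item[(b)] In the plane of $F_j$, the vector $d_j$ points strictly to the side of the line $o+\R e_j$ that contains
    $F_j$. The same holds for $d_{j-1}$ and $G_j$.
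  \item[(c)] The two cones at $d_j$ form a fold whose upper face has the larger slope.
  \end{enumerate}
  These conditions are open, by Lemma~\ref{lem:stable}. So it suffices to check them in the limit $\eta=0$, $H=\infty$.
  We move $o$ to the origin and undo the shear that is common to the $q$ copies. Then $e_j=(0,j\gamma,1)$, and $F_j$ and
  $G_j$ lie in the halfplanes
  \[
  y=(m_F+jM)x+j\gamma z,\ \ x\ge0\qquad\text{and}\qquad y=(m_G+jM)x+j\gamma z,\ \ x\ge0 .
  \]
  Put $t_1:=M-\delta$ and $t_2:=M+\delta/(q-1)$, so $0<t_1<t_2$. The $x$-coordinate of $d_j$ is $\gamma/t_1$ for $j<q-1$,
  and it is $\gamma/t_2$ for $j=q-1$. This gives (b).

  The cones meet the plane $x=0$ in the distinct rays spanned by the $e_j$. In the plane $x=1$ we use the coordinate
  $t:=-\gamma z$. There the cones that belong to $F_j$ and $G_j$ are the graphs of the functions
  \[
  y=m_F+j(M-t)\qquad\text{and}\qquad y=m_G+j(M-t).
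  \]
  The domain is $t\le t_2$ for $G_0$ and $F_{q-1}$, and it is $t\le t_1$ for all others. For $t<t_1$ the values increase
  strictly in the order $G_0,F_0,G_1,F_1,\dots,G_{q-1},F_{q-1}$. At $t=t_1$ exactly the pairs $F_j,G_{j+1}$ with $j<q-1$
  meet. The graph for $G_0$ stays below the one for $F_{q-1}$ until they meet at $t=t_2$. This proves (a). The upper face
  at $d_j$ is $G_{j+1}$ for $j<q-1$, and it is $F_{q-1}$ for $j=q-1$. Since $M>\delta>0$, we also get (c).

  \emph{Step 4: The new surface.} At every junction we replace
  \[
  F_j\ \text{ by }\ \conv(F_j\cup\{o+\eps d_j\})\qquad\text{and}\qquad G_j\ \text{ by }\ \conv(G_j\cup\{o+\eps d_{j-1}\}).
  \]
  Both old edges of a face at $o$ point upwards, while the new vector points downwards. By (b) it follows that for small
  $\eps$ the new point lies beyond the boundary edge $ou$ of the face, and strictly beneath all its other edges. So the
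  face gains exactly one vertex, its new tip. Its corner cones at $v_0,\dots,v_L$ do not change, and its corner cone at
  $v_{L+1}:=o$ becomes the cone from~(a).

  Faces that were disjoint stay disjoint for small $\eps$. Any other two faces have a common vertex, which is not of
  type~$u$. Their new corner cones at this vertex meet only in the apex, or in the ray spanned by a common edge. At a
  junction this holds by (a), and at the other vertices it is inherited from~$S$. So the two faces meet in just this
  vertex or this edge. We have thus obtained a polyhedral surface $S'$ with boundary. It is connected, since any two
  copies whose indices differ in one position are joined at a junction. After a translation by $(0,0,\eps)$ it satisfies
  (F1), (F2), and (F3) for the length $L+1$.

  \emph{Step 5: The parallel redrawing.} The interior edge of $S$ at a tip $w$ has the direction $(O(1/H),O(1/H),1)$. We
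  add a multiple of it to $X_w$ such that the linear form $M_wx+\gamma_wz$ vanishes at the new vector $X_w$. Its
  $z$-coordinate $\zeta_w$ stays bounded as $H\to\infty$. To the vertex $g_\sigma(v)$ of $S'$ we now assign the vector
  \[
  \bar g_\sigma(X_v)-\Big(\eta\sum_{w\in W}\sigma_w\gamma_w\zeta_w,\ 0,\ 0\Big).
  \]
  If $v$ is a tip, then this vector does not depend on $\sigma_v$. So it is well defined at the junctions. A new tip gets
  the same vector as its junction. At all vertices of the face that extends $g_\sigma F$, the form $\ell_{g_\sigma F}$
  then takes the value
  \[
  s_F+\eta\,\Big(m_F+\sum_w\sigma_wM_w\Big)\sum_w\sigma_w\gamma_w\zeta_w\ =\ s_F+O(\eta),
  \]
  where the error term is uniform for large $H$. For small $\eta$ this has the sign of $s_F$. Adjacent faces of $S'$
  extend copies of adjacent faces of $S$, so (F4) holds.
\end{proof}

\subsection{Closing the surface}

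Joining a surface to a nearby copy of itself is a device that goes back to McMullen, Schulz, and Wills~\cite{MSW83}.
Here the two copies are joined along their boundaries.

\begin{theorem}[Unbounded fatness]\label{thm:fat}
  For all $p\ge3$ and $q\ge2$ there is a closed polyhedral surface in $\R^3$ with
  \[
  \frac{f_1}{f_0+f_2}\ \ge\ \frac{pq}{p+10q}.
  \]
  At least one third of its faces are $p$-gons that have at least $p-3$ vertices of degree~$2q$. In particular, the
  average face size $2f_1/f_2$ and the average degree $2f_1/f_0$ can be arbitrarily large at the same time.
\end{theorem}

\begin{proof}
  Let $S$ be a folded surface of length $L=p-3$. If a vertex $v$ lies in exactly two faces, then its three edges are
  linearly independent. So we may assume that $X_v$ is not in the span of its two boundary edges.

  For small $\tau>0$ the points $v+\tau X_v$, where $v$ runs through the vertices of a face $F$, form a convex polygon
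  $F^\tau$. By (F4) it lies in a plane parallel to that of $F$ and different from it. Let $P_F:=\conv(F\cup F^\tau)$.
  Corresponding edges of $F$ and $F^\tau$ are nearly parallel. Hence the segments $I_v:=[v,v+\tau X_v]$ are edges of the
  $3$-polytope $P_F$, and between two consecutive ones there is either a trapezoid or a pair of triangles. We show that
  the polytopes $P_F$ form a polytopal complex. For small $\tau$, disjoint faces yield disjoint polytopes.

  Let $vv'$ be an interior edge, with upper face $F$ and lower face $G$. Both $\ell_F$ and $\ell_G$ vanish at
  $X_v-X_{v'}$, so this vector is parallel to the edge. Thus $I_v$ and $I_{v'}$ span a trapezoid. The affine function
  $x\mapsto(s_G\ell_F-s_F\ell_G)(x-v)$ vanishes on it. Since the edge is a fold, this function has the sign of $-s_F$ at
  the other vertices of $F$, and the sign of $-s_G$ at the other vertices of~$G$. These signs are opposite. So $P_F$ and
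  $P_G$ meet exactly in the trapezoid, which is a facet of both.

  If $F$ and $G$ have only a vertex $v$ in common, then $v$ is an interior vertex. We project the corner cones at $v$
  along $X_v$. Each of them is mapped injectively, and by the previous paragraph consecutive cones are mapped to opposite
  sides of their common ray. So the link of $v$ winds monotonically around the axis $\R X_v$. As it is a simple closed
  curve on the sphere, it winds exactly once. Hence the images of $C(F,v)$ and $C(G,v)$ meet only in the origin. The two
  edges of $F^\tau$ at $v+\tau X_v$ are parallel to those of $F$ at $v$, so $P_F\subset I_v+C(F,v)$. The same holds
  for~$G$. It follows that $P_F\cap P_G=I_v$.

  Thus the union of the $P_F$ is homeomorphic to $S\times[0,1]$. Its boundary is a closed connected surface. It consists
  of the faces $F$ and $F^\tau$, and of one or two faces for each boundary edge of~$S$. Two adjacent faces could be
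  coplanar only along a segment $I_v$ for which $v$ lies in exactly two faces of~$S$. As $\tau\to0$, their planes converge
  to the planes through $v$ spanned by $X_v$ and by one of the boundary edges at~$v$. These are different by our choice
  of~$X_v$.

  Let $n$ be the number of faces of $S$. By (F1) it has $nL/(2q)$ interior vertices and $n(L+1)/2$ interior edges, as well
  as $2n$ boundary vertices and $2n$ boundary edges. So the closed surface has
  \[
  f_0=\Big(\frac Lq+4\Big)n,\qquad f_1\ge(L+7)\,n,\qquad f_2\le 6n .
  \]
  This gives the inequality. The $2n$ faces $F$ and $F^\tau$ are the required $p$-gons.
\end{proof}

\begin{remark}
  The surfaces are very large. One step of Proposition~\ref{prop:folded} turns $n$ faces into $nq^{n/2}$ faces. We do not
  know how fast the fatness can grow with the size of a surface.
\end{remark}

\subsection{The $f$-vectors of polyhedral surfaces}

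Call a point of $\R^2$ a \emph{limit shape} if it is the limit of the points $(f_0/f_1,f_2/f_1)$ for a sequence of closed
polyhedral surfaces in $\R^3$ with $f_1\to\infty$. The convex hull of the limit shapes encodes the homogeneous linear
inequalities that hold for the $f$-vectors up to an error of $o(f_1)$. To determine it we need the following obstruction.

\begin{proposition}[Betke and Gritzmann \cite{BG}]\label{prop:BG}
  A closed polyhedral surface with convex faces has fewer than $2f_2$ vertices of odd degree.
\end{proposition}

\begin{corollary}[Limit shapes]\label{cor:fvectors}
  The convex hull of the limit shapes is the pentagon
  \[
  \big\{(s,t)\ \big|\ s\ge0,\ \ 0\le t\le\tfrac23,\ \ s+t\le1,\ \ 2s-t\le1\big\}.
  \]
\end{corollary}

\begin{proof}
  We have $3f_2\le2f_1$ and $f_0+f_2\le f_1+2$. By Proposition~\ref{prop:BG} fewer than $2f_2$ vertices have degree~$3$, so
  $2f_1>4f_0-2f_2$. Hence all limit shapes lie in the pentagon.

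  Its vertices $(\frac23,\frac13)$ and $(\frac13,\frac23)$ are the limit shapes of simple and of simplicial $3$-polytopes.
  The vertices $(\frac12,0)$ and $(0,\frac23)$ come from the surfaces of types $\{p,4\}$ and $\{3,q\}$, which exist
  in~$\R^3$ for all $p\ge5$ and $q\ge7$ by~\cite{MSW83}. The last vertex $(0,0)$ is a limit shape by
  Theorem~\ref{thm:fat}, with $p=q\to\infty$.
\end{proof}

\end{document}
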